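\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\SL}{\operatorname{SL}}

\title{Thompson's group $T$ is sharply 2-transitive}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20B22; Secondary 20E32, 20F65}
\keywords{sharply $2$-transitive, Thompson's group, finitely presented simple group, malnormal subgroup.}

\begin{document}

\begin{abstract}
We prove that Thompson's group $T$ acts sharply $2$-transitively on a set, in $2^{\aleph_0}$ inequivalent ways. This gives the first infinite sharply $2$-transitive group that is both finitely presented and simple. More generally, the Higman--Thompson group $T_{n,r}$ admits a sharply $2$-transitive action if and only if $n$ is even. The actions are non-split and of characteristic $2$, and their point stabilizers are free groups.
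\end{abstract}

\maketitle

\section{Introduction}

An action of a group $G$ on a set with at least two points is \emph{sharply $2$-transitive} if any ordered pair of distinct points is taken to any other by exactly one element of $G$. The basic example is the group of maps $x\mapsto ax+b$ of a field. One says that $G$ \emph{splits} if, as in this example, it has a nontrivial abelian normal subgroup. The split groups are exactly the affine groups of near-fields. Zassenhaus \cite{Z} proved in the 1930s that finite sharply $2$-transitive groups split, and it took about eighty years before Rips, Segev and Tent \cite{RST} found an infinite one that does not. It is natural to ask how far a finitely presented group can be from satisfying Zassenhaus' theorem.

\begin{question}\label{q:main}
Can an infinite finitely presented simple group be sharply $2$-transitive?
\end{question}

Theorem \ref{thm:main} answers this positively. No new group has to be constructed: one of the first infinite finitely presented simple groups, found by Thompson in 1965, is already an example.

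We recall some basic facts, for which see \cite{Kerby}. A sharply $2$-transitive group contains involutions, and they form a single conjugacy class. The action has \emph{characteristic $2$} if they have no fixed points. Otherwise every point is fixed by exactly one involution, and all products of two distinct involutions have the same order. The characteristic is then this order if it is finite, and $0$ if it is not.

The first non-split examples \cite{RST,TZ} have characteristic $2$. Examples of characteristic $0$ are due to Rips and Tent \cite{RT}, and examples of large prime characteristic to Amelio, Andr\'e and Tent \cite{AAT}. Linear sharply $2$-transitive groups split unless the action has characteristic $2$ \cite{GG1,GMS}. In the remaining case Glasner and Gulko \cite{GG2} found non-split examples inside $\SL_3(\R)$, and Amelio and Andr\'e \cite{AA} found them inside $\SL_3(\Z)$.

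Two lines of work come closest to Question \ref{q:main}. Andr\'e and Tent \cite{AT} constructed infinite simple sharply $2$-transitive groups, and Andr\'e and Guirardel \cite{AG} constructed finitely generated ones. These arise as limits of infinite sequences of extensions and quotients, a process which does not provide a finite presentation. On the other hand, de la Nuez Gonz\'alez and Sullivan \cite{NS} obtained finitely presented examples. These are virtually free, hence residually finite. Finitely generated linear groups are residually finite as well, so they cannot answer Question \ref{q:main} either.

\begin{defi}
Let $n\ge2$ and $r\ge1$ be integers. Put $\Lambda=\Z[1/n]$, and consider the circle $S=\R/r\Z$ with its dense subset $D=\Lambda/r\Z$. The \emph{Higman--Thompson group} $T_{n,r}$ consists of the orientation preserving piecewise affine homeomorphisms of $S$ that preserve $D$, have all their slopes in $n^{\Z}$, and have finitely many breakpoints, all in $D$. Thompson's group $T$ is $T_{2,1}$.
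\end{defi}

All these groups are finitely presented, and even of type $F_\infty$, and the groups $T_{n,1}$ are simple. See \cite[Section 4]{Brown}, and \cite{CFP} for the case of $T$.

\begin{theorem}\label{thm:main}
Let $G$ be Thompson's group $T$, or more generally $T_{n,r}$ with $n$ even. Then $G$ admits $2^{\aleph_0}$ pairwise inequivalent sharply $2$-transitive actions. These actions are non-split and of characteristic $2$, and their point stabilizers are free groups of infinite rank.
\end{theorem}

\begin{cor}\label{cor:simple}
There are infinitely many isomorphism types of infinite simple sharply $2$-transitive groups that are finitely presented, and even of type $F_\infty$.
\end{cor}

The theorem should be compared with a result of Le Boudec and Matte Bon \cite{LM}. For a class of groups of circle homeomorphisms that includes $T$, they show that every faithful $3$-transitive action is the action on an orbit in the circle. In particular $T$ has no such action. Theorem \ref{thm:main} shows that there is no similar description of the $2$-transitive actions, since stabilizers in $T$ of points of the circle are not free.

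The characteristic in Theorem \ref{thm:main} is forced. Two involutions of $T_{n,r}$ that agree on an arc commute with a common nontrivial element, and for distinct involutions this cannot happen in characteristic other than $2$. Thompson's other two groups are not sharply $2$-transitive, because $F$ has no involutions and $V$ has non-conjugate ones. The same obstructions account for the restriction on $n$.

\begin{theorem}\label{thm:odd}
If $n$ is odd then $T_{n,r}$ has no sharply $2$-transitive action.
\end{theorem}

\begin{proof}
At first let $n$ be arbitrary. For $x,y\in\Lambda$ write $x\equiv y$ if they have the same image in $\Lambda/(n-1)\Lambda\cong\Z/(n-1)\Z$. Every power of $n$ is congruent to $1$. Hence, if $\tilde g\colon\R\to\R$ is a lift of an element of $T_{n,r}$, the class of $\tilde gx-x$ does not depend on $x\in\Lambda$. These classes add under composition.

An involution $w$ has a unique lift whose square is $x\mapsto x+r$. Let $\kappa(w)$ be the class associated with this lift. It is a conjugacy invariant of $w$, and it solves the equation
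\begin{equation}\label{eq:kappa}
2\kappa=r\quad\text{in }\Z/(n-1)\Z .
\end{equation}
Every solution $\kappa$ occurs. Indeed, take an integer $k\ge r$ in the class $\kappa$. Starting from the $r$ unit intervals and repeatedly cutting one interval into $n$ equal parts, we can divide $S$ into $2k$ arcs. Moving each arc affinely $k$ places forward gives an involution with invariant $\kappa$.

If $n$ is odd, then \eqref{eq:kappa} has either no solution or two solutions. So $T_{n,r}$ has either no involutions or two that are not conjugate.
\end{proof}

The algebraic plan of the proof of Theorem \ref{thm:main} is that of \cite{RST}. One fixes an involution $t$ and enlarges a malnormal subgroup $A$ step by step, adjoining elements $f$ and $tfv^{-1}$ in order to bring a given element $v$ into the double coset of $t$. The idea of finding $f$ inside a fixed ambient group, using contracting dynamics, is taken from \cite{GG2}. Building a maximal subgroup of a given group by infinitely many rounds of ping-pong goes back to Margulis and Soifer \cite{MS}.

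In \cite{GG2} the subgroup has to be malnormal only in the group generated so far, which is a free product or an HNN extension. Here it has to be malnormal in all of $T$, and this is the main difficulty. We meet it by planting in $f$ a \emph{marker}, a short arc on which the derivative makes three very large jumps. The sum of the jumps along an orbit is a classical conjugacy invariant of piecewise affine maps, related to the Mather invariant (see \cite{Minakawa,BS,BM}). The markers allow us to locate each letter of a word from this invariant, and then to recover a conjugating element on the whole circle from what it does to a single marker. The method depends on involutions having no fixed points, and it leaves the following open.

\begin{question}
Is there a finitely presented simple sharply $2$-transitive group of characteristic different from $2$?
\end{question}

\section{Proof}

From now on $n$ is even and $G=T_{n,r}$. Equation \eqref{eq:kappa} then has exactly one solution. So $G$ contains an involution $t$, which we fix, and all involutions have the same invariant $\kappa$. Groups act on the left. Arcs are closed and nondegenerate, and $W^\circ$ denotes the interior of a set $W\subset S$.

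\subsection{The main induction}

A subgroup $A\le G$ is \emph{malnormal} if $gAg^{-1}\cap A=1$ for all $g\in G\smallsetminus A$. An action of $A$ on an open set $\Omega\subset S$ is \emph{properly discontinuous} if for each compact $W\subset\Omega$ there are only finitely many $a\in A$ with $aW\cap W\neq\emptyset$.

\begin{defi}
A subgroup $A\le G$ is \emph{admissible} if
\begin{enumerate}
\item $A$ is free of finite rank,
\item $A$ is malnormal in $G$,
\item $A$ acts properly discontinuously on an invariant open set $\Omega$ with $D\subset\Omega\subset S$.
\end{enumerate}
\end{defi}

The trivial subgroup is admissible. An admissible subgroup is torsion-free, so it does not contain $t$, and it acts freely on $\Omega$. The work lies in the following statement.

\begin{theorem}\label{thm:tec}
Let $A$ be admissible and $v\in G\smallsetminus A$. Then $A$ is a free factor of an admissible subgroup $A_1$ such that $v\in A_1tA_1$.
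\end{theorem}

Call a chain $A_0\le A_1\le\cdots$ of admissible subgroups \emph{complete} if each is a free factor of the next and every element of $G$ lies in $A_k\cup A_ktA_k$ for some $k$.

\begin{cor}\label{cor:tec}
Every admissible subgroup is the first term of a complete chain. The union $B$ of any complete chain is a free group, and the action of $G$ on $G/B$ is sharply $2$-transitive of characteristic $2$.
\end{cor}

\begin{proof}
Enumerate $G=\{v_0,v_1,\dots\}$. Put $A_{k+1}=A_k$ if $v_k\in A_k$, and otherwise obtain $A_{k+1}$ from Theorem \ref{thm:tec} applied to $A_k$ and $v_k$. This chain is complete.

In any complete chain we can choose nested bases, so $B$ is free. In particular $B$ contains no involution. We have $G=B\sqcup BtB$, so the action on $G/B$ is $2$-transitive and involutions fix no point. If $gBg^{-1}\cap B\neq1$, then $gA_kg^{-1}\cap A_k\ne1$ for some $k$, and so $g\in A_k\le B$. Thus only the identity fixes two points.
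\end{proof}

\subsection{Jumps and standard arcs}

The \emph{jump} of $g\in G$ at $z\in D$ is the integer
\[
J(g)(z)=\log_n\frac{g'_+(z)}{g'_-(z)},
\]
where $g'_\pm$ are the one-sided derivatives. The function $J(g)$ has finite support, and the chain rule gives
\[
J(g_1g_2)(z)=J(g_1)(g_2z)+J(g_2)(z).
\]

A \emph{standard arc of level $k\ge1$} is the image in $S$ of an interval $[jn^{-k},(j+1)n^{-k}]$ with $j\in\Z$. We say that $g\in G$ is \emph{standard on} a standard arc $W$ if it maps $W$ affinely onto a standard arc. It is then standard on all standard subarcs of $W$. The following elementary facts are well known.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item\label{b:std} Each $g\in G$ is standard on all standard arcs of sufficiently high level.
\item\label{b:int} If $x<x'$ and $y<y'$ lie in $\Lambda$ and $x'-x\equiv y'-y$, then there is a piecewise affine homeomorphism $[x,x']\to[y,y']$ with slopes in $n^\Z$ and breakpoints in $\Lambda$.
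\item\label{b:rig} If $g\in G$ is the identity on some arc, and $J(g)(z)=0$ for every $z\in D$ fixed by $g$, then $g=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (\ref{b:std}) holds because $g$ has finitely many pieces, each of the form $x\mapsto n^jx+y$ with $y\in\Lambda$. For (\ref{b:int}), cut both intervals into pieces whose lengths are powers of $n$. The two numbers of pieces are congruent modulo $n-1$, so we can make them equal by cutting further, and then match the pieces affinely. For (\ref{b:rig}), suppose $g\ne1$. An endpoint of a maximal arc on which $g$ is the identity is then both a fixed point and a breakpoint.
\end{proof}

\begin{lemma}\label{lem:adm}
Let $A$ be admissible, with open set $\Omega$.
\begin{enumerate}
\item\label{a:bd} The numbers $|J(a)(z)|$, for $a\in A$ and $z\in D$, are bounded.
\item\label{a:arcs} For every $v\in G\smallsetminus A$ there are arcs $I,K$ with endpoints in $D$ such that the arcs $aI$, $avI$, $aK$, $atK$ $(a\in A)$ lie in $\Omega$ and are pairwise disjoint.
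\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{a:bd}) Let $\mathcal B$ consist of a basis of $A$ and its inverses, and write $a=b_k\cdots b_1$ as a reduced word in $\mathcal B$. The points $z_j=b_j\cdots b_1z$ are distinct, since $A$ acts freely on $D$. Hence $J(a)(z)=\sum_jJ(b_j)(z_{j-1})$ has absolute value at most $\sum_{b\in\mathcal B}\sum_{y\in D}|J(b)(y)|$.

(\ref{a:arcs}) We first find $x\in D$ with $vx\notin Ax$. Suppose instead that for every $x\in D$ there is $a_x\in A$, necessarily unique, with $vx=a_xx$. Take a neighbourhood $W$ of $x$ that is disjoint from its other $A$-translates. For $x'\in D$ close to $x$, the points $x'$ and $a_x^{-1}vx'$ lie in $W$ and in the same $A$-orbit, so they are equal. Thus $v$ agrees with $a_x$ near $x$. Now fix $x$ and put $g=a_x^{-1}v$. If $z\in D$ is fixed by $g$, then $a_z=a_x$, so $g$ is the identity near $z$. Lemma \ref{lem:basic}(\ref{b:rig}) gives $v=a_x\in A$, a contradiction.

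So there is $x\in D$ with $vx\notin Ax$, and likewise there is $y\in D$ with $ty\notin Ay$. The action on $\Omega$ is free and properly discontinuous, so $x$ has a neighbourhood $W$ for which the sets $aW$, $avW$ $(a\in A)$ are pairwise disjoint. Each orbit meets $W\cup vW$ at most once. After moving $x$ within $W\cap D$ we may therefore assume that $x,vx,y,ty$ lie in four different orbits. Take for $I$ and $K$ small arcs around $x$ and $y$.
\end{proof}

\subsection{The new generators}\label{sec:gens}

Fix $A$ and $v$ as in Theorem \ref{thm:tec}, and let $\Omega$ be the open set of $A$. The following reduction is from \cite[Section 2]{RST}.

\begin{lemma}\label{lem:cases}
It suffices to prove Theorem \ref{thm:tec} in the following two cases.
\begin{enumerate}
\item[\textup{(I)}] The double cosets $AtA$, $AvA$ and $Av^{-1}A$ are distinct.
\item[\textup{(II)}] The element $v$ is an involution and $v\notin AtA$.
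\end{enumerate}
\end{lemma}

\begin{proof}
If $v\in AtA$ take $A_1=A$. Otherwise $v^{-1}\notin AtA$ as well. So either (I) holds, or $v^{-1}=avb$ for some $a,b\in A$. In the latter case $(va)^2=b^{-1}a$ lies in $A$ and commutes with $va\notin A$, so it is trivial by malnormality. Replacing $v$ by $va$ puts us in case (II).
\end{proof}

We are going to choose an element $f\in G$ and two standard arcs $Q$ and $R$. Put $h=tfv^{-1}$. In case (II) we will arrange that $h=f$. We call $f,h$ the \emph{positive letters} and $f^{-1},h^{-1}$ the \emph{negative letters}. There are thus four letters in case (I) and two in case (II). To each letter $s$ we attach a set $Q_s\subset S$, a letter $s^*$ and an element $c_s\in G$ as follows.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cccc}
s & f & h & f^{-1} & h^{-1}\\ \hline
Q_s\text{ in case (I)} & Q & tQ & R & vR\\
Q_s\text{ in case (II)} & Q\cup tQ & Q\cup tQ & R\cup vR & R\cup vR\\
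s^* & h & f & h^{-1} & f^{-1}\\
c_s & t & t & v & v^{-1}
\end{array}
\]
For every letter $s$, the table and the relation $hv=tf$ give
\begin{equation}\label{eq:star}
c_sQ_s=Q_{s^*},\qquad s^*c_{s^{-1}}=c_ss .
\end{equation}

\begin{prop}\label{prop:f}
We can choose $f,Q,R$, with $h=f$ in case \textup{(II)}, so that the following hold.
\begin{enumerate}
\item[\textup{(a)}] The element $t$ is standard on $Q$ and $v$ is standard on $R$. The arcs $aQ$, $atQ$, $aR$, $avR$ $(a\in A)$ lie in $\Omega$ and are pairwise disjoint.
\item[\textup{(b)}] For every letter $s$ we have $S=Q_s^\circ\cup sQ_{s^{-1}}^\circ$.
\item[\textup{(c)}] Let $s,s'$ be letters and $a\in A$, with $(a,s')\ne(1,s^{-1})$. Then $sa$ is standard on each component of $Q_{s'}$, and maps it into $Q_s^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The arcs.} Take $I,K$ from Lemma \ref{lem:adm}(\ref{a:arcs}). Choose $k$ so large that $t$, $v^{\pm1}$, and the elements of a basis of $A$ and their inverses are standard on all standard arcs of level $k$. Let $Z_0$ be the set of endpoints of these arcs. Increasing $k$, we may assume that $Z_0$ contains the endpoints of $I,vI,K,tK$. Put $Z=Z_0\cup vZ_0\cup tZ_0$.

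Each $A$-orbit meets $I\cup vI\cup K\cup tK$ at most once, so $AZ$ meets this set in finitely many points. Choose standard arcs $R\subset I^\circ$ and $Q\subset K^\circ$ such that $R,vR,Q,tQ$ miss $AZ$. An arc missing $Z_0$ lies in a standard arc of level $k$, so (a) holds. For the same reason, induction on word length shows that every $a\in A$ is standard on each of $R,vR,Q,tQ$.

\emph{The element $f$.} In case (I) let both $\sigma$ and $\tau$ be the translation $x\mapsto x+r$ of $\R$. In case (II) let $\sigma$ and $\tau$ be the lifts of $v$ and $t$ whose squares are this translation, and recall that $\kappa(v)=\kappa(t)$. In both cases all the differences $\sigma x-x$ and $\tau y-y$, for $x,y\in\Lambda$, are congruent to each other.

Lift $I,R,K,Q$ to intervals $[x_1,x_4]$, $[x_2,x_3]$, $[y_1,y_4]$, $[y_2,y_3]$, with $x_1<\dots<x_4$ and $y_1<\dots<y_4$. By the choice of $I$ and $K$ we have $x_4<\sigma x_1$ and $\tau^{-1}y_4<y_1$. Put
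\[
P=[x_4,\sigma x_1],\qquad P'=[\tau^{-1}y_4,y_1].
\]
Every congruence class is dense in $\R$, so we can choose points of $\Lambda$ with
\[
x_2<\xi<x_3,\qquad y_2<\eta_1<\eta_2<\eta_3<y_3,
\]
\[
\xi\equiv\tau^{-1}y_4,\qquad \eta_1\equiv x_3,\qquad \eta_2\equiv x_4,\qquad \eta_3\equiv\sigma x_2 .
\]
Consider the affine bijections $P'\to E$ and $P\to E'$ of slope $n^{-j}$ onto intervals $E$ and $E'$ with left endpoints $\xi$ and $\eta_2$. For $j$ large we have $E\subset(x_2,x_3)$ and $E'\subset(\eta_1,\eta_3)$, and both maps take standard arcs of level $k$ to standard arcs. Use these maps to define $\tilde f$ on part of $[\xi,\sigma\xi]$ by
\[
E\to P',\qquad x_3\mapsto\eta_1,\qquad P\to E',\qquad \sigma x_2\mapsto\eta_3,\qquad \sigma\xi\mapsto y_4 .
\]
This partial map is increasing, and $\tilde fx\equiv x$ at every $x\in\Lambda$ where it is defined. By Lemma \ref{lem:basic}(\ref{b:int}) it extends over the four gaps to a homeomorphism $[\xi,\sigma\xi]\to[\tau^{-1}y_4,y_4]$. Extend it to $\R$ by the rule $\tilde f\sigma=\tau\tilde f$. The result commutes with $x\mapsto x+r$ and defines an element $f\in G$. In case (II) we have $fv=tf$, that is, $h=f$.

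\emph{Property \textup{(b)}.} The map $\tilde f$ takes $[x_3,\sigma x_2]$ into $(y_2,y_3)$. The set $S\smallsetminus Q_{f^{-1}}^\circ$ is the image in $S$ of $[x_3,\sigma x_2]$ in case (I), and is the union of this arc and its $v$-translate in case (II). So $f$ maps it into $Q_f^\circ$, which is (b) for $f$. Applying $t$ gives (b) for $h$, by \eqref{eq:star}. Applying $s^{-1}$ to (b) for $s$ gives (b) for $s^{-1}$.

\emph{Property \textup{(c)}.} Regard $P,P'$ as arcs of $S$. By construction $f$ is standard on every standard arc in $P$ that misses $Z_0$, and maps it into $Q$. It follows that $h=tfv^{-1}$ is standard on every standard arc in $vP$ that misses $Z$. In the same way $f^{-1}$ and $h^{-1}=vf^{-1}t$ are standard on the standard arcs missing $Z$ that lie in $P'$ and in $tP'$ respectively.

Let $W$ be a component of $Q_{s'}$. We know that $a$ is standard on $W$ and that $aW$ misses $Z$. Since $(a,s')\neq(1,s^{-1})$, the arc $aW$ is disjoint from those of the arcs $I,vI,K,tK$ that meet $Q_{s^{-1}}$. In case (I) it therefore lies in $P$, $vP$, $P'$ or $tP'$ according as $s$ is $f$, $h$, $f^{-1}$ or $h^{-1}$. In case (II) it lies in $P$ or $vP$ if $s=f=h$, and in $P'$ or $tP'$ if $s=f^{-1}=h^{-1}$. In all cases $s$ is standard on $aW$. Finally $saW$ is disjoint from $sQ_{s^{-1}}$, so it lies in $Q_s^\circ$ by (b).
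\end{proof}

We now plant the markers. Write $f_0$ for the element just constructed. It maps the right endpoint of $R$ into $Q^\circ$. Hence there is an arc $M\subset R^\circ$, with endpoints in $D$, such that $f_0M\subset Q^\circ$ and $f_0$ is affine on a neighbourhood of $M$. Fix a point of $M^\circ\cap D$ and call it the \emph{centre} of $M$. It divides $M$ into two \emph{halves}.

Let $\beta\in G$ be the identity outside $M$, and let it map each half to itself with successive slopes $n,1,n^{-1}$. (The first and last pieces have lengths $\delta$ and $n\delta$, for a small positive $\delta\in\Lambda$.) For an integer $N\geq1$, to be fixed shortly, put
\[
f=f_0\beta^N\quad\text{in case (I)},\qquad f=f_0\,\beta^N(v\beta^Nv)\quad\text{in case (II)}.
\]
In case (II) the element $\beta^N(v\beta^Nv)$ commutes with $v$, because $M$ and $vM$ are disjoint. So we still have $h=f$. Each letter $s$ has been changed only inside $Q_{s^{-1}}^\circ$, and therefore (a), (b) and (c) still hold.

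We call $M$ a \emph{marker} of $f$, $vM$ a marker of $h$, $fM$ a marker of $f^{-1}$, and $tfM=hvM$ a marker of $h^{-1}$. Their centres are the corresponding images of the centre of $M$. Each letter has one marker in case (I) and two in case (II). Every marker of $s$ lies in $Q_{s^{-1}}^\circ\cap s^{-1}Q_s^\circ$. Moreover $c_{s^{-1}}$ carries the markers of $s$ to those of $s^*$, and centres to centres. In case (II) it exchanges the two markers of $s$.

The jump of $\beta^N$ is $2N$ at the centre of $M$ and $N$ at both endpoints. At every other point it is $0$, $-1$ or $-2$, since an orbit of $\beta$ inside one half passes at most once through each of the two interior breakpoints. The maps $f_0$ and $v$ are affine near $M$, and $t$ is affine near $fM$. By the chain rule and Lemma \ref{lem:adm}(\ref{a:bd}) there is therefore a constant $C$, independent of $N$, with the following property.
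\begin{enumerate}
\item[(d)] \emph{The jump of a letter $s$ is $\pm2N$ at the centres of its markers and $\pm N$ at their endpoints, the sign being the sign of the letter. All other jumps of letters, and all jumps of elements of $A$, have absolute value at most $C$.}
\end{enumerate}
We fix $N>3C$, and set $A_1=\langle A,f,h\rangle$.

\subsection{Ping-pong}

\begin{prop}\label{prop:pp}
The group $A_1$ is the free product of $A$ and the free group on the positive letters. It acts properly discontinuously on an invariant open set $\Omega_1$ containing $D$.
\end{prop}

\begin{proof}
Let $s$ be a positive letter. Shrink each component of $Q_{s^{-1}}$ slightly to an arc with endpoints outside $D$, and call the resulting set $U_{s^{-1}}$. By (b) we can do this so that $U_s=s(S\smallsetminus U_{s^{-1}}^\circ)$ lies in $Q_s^\circ$. Then for every letter $s$ we have
\begin{equation}\label{eq:pp}
U_s\subset Q_s^\circ,\qquad \partial U_s\cap D=\emptyset,\qquad s(S\smallsetminus U_{s^{-1}})=U_s^\circ .
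\end{equation}
Let $U$ be the union of the sets $U_s$. It is a compact subset of $\Omega$, so $\Omega_0=\Omega\smallsetminus AU$ is open. This set is $A$-invariant, and it is nonempty because it contains the endpoints of $Q$.

Consider a word $w=a_ks_k\cdots a_1s_1a_0$ with $k\ge1$, letters $s_i$ and elements $a_i\in A$, which is reduced in the sense that $(a_i,s_i)\ne(1,s_{i+1}^{-1})$ for $1\le i<k$. By (a), \eqref{eq:pp} and induction on $k$ we have $w\Omega_0\subset a_kU_{s_k}$. In particular $w\Omega_0\cap\Omega_0=\emptyset$. This proves the first assertion. It also shows that $\Omega_1=A_1\Omega_0$ is the disjoint union of the open sets $w\Omega_0$, for $wA\in A_1/A$. Since $A$ acts properly discontinuously on $\Omega_0$, so does $A_1$ on $\Omega_1$.

Suppose that some point of $D$ is not in $\Omega_1$. As $D\subset\Omega$, its $A_1$-orbit $O$ is contained in $AU$. For $z\in O\cap U_s$, define the \emph{height} of $z$ to be the least $j$ such that $z$ is a division point when the component of $Q_s$ containing it is cut into $n^j$ equal parts. Take $z\in O\cap U$ of least height, say $z\in U_s$. By \eqref{eq:pp} we have $z\in U_s^\circ$ and hence $s^{-1}z\notin U_{s^{-1}}$. Therefore $s^{-1}z=az'$ with $a\in A$, $z'\in O\cap U_{s'}$ and $(a,s')\ne(1,s^{-1})$.

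The point $z'$ is interior to a component of $Q_{s'}$. By (c), the element $sa$ maps this component affinely onto a proper standard subarc of a component of $Q_s$. So $z=saz'$ has greater height than $z'$, a contradiction.
\end{proof}

\subsection{Malnormality}

By Proposition \ref{prop:pp} the group $A_1$ is torsion-free and acts freely on $D$. Let $1\ne w\in A_1$ and $z\in D$. The points $w^kz$ $(k\in\Z)$ are distinct, so any given element of $G$ has jump $0$ at all but finitely many of them. By the chain rule, $J(w^k)(z)$ is eventually constant in both directions. Put
\[
\alpha_w(z)=\lim_{k\to-\infty}J(w^k)(z),\qquad \omega_w(z)=\lim_{k\to+\infty}J(w^k)(z),\qquad \mu_w=\omega_w-\alpha_w .
\]
Thus $\mu_w(z)=J(w^{2k})(w^{-k}z)$ for large $k$, which is the sum of the jumps of $w$ along the orbit of $z$.

Suppose that $g\in G$ and $w'=gwg^{-1}\in A_1$. Taking jumps in $gw^k=w'^kg$ and letting $k\to\mp\infty$, we obtain
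\begin{equation}\label{eq:conj}
J(g)(z)=\alpha_w(z)-\alpha_{w'}(gz)=\omega_w(z)-\omega_{w'}(gz),\qquad \mu_w(z)=\mu_{w'}(gz).
\end{equation}

Every element of $A_1$ is conjugate in $A_1$ either to an element of $A$ or to a \emph{cyclically reduced word}. By this we mean a product
\[
w=a_{\ell-1}s_{\ell-1}\cdots a_0s_0\qquad(\ell\ge1)
\]
of letters $s_i$ and elements $a_i\in A$ such that $(a_i,s_i)\ne(1,s_{i+1}^{-1})$ for all $i\in\Z$, where the sequences $(a_i)$ and $(s_i)$ are extended with period $\ell$. Given such a word, define elements $p_i,q_i\in A_1$ and open sets $X_i,Y_i\subset S$, for all $i\in\Z$, by
\[
p_0=1,\qquad q_i=s_ip_i,\qquad p_{i+1}=a_iq_i,\qquad
X_i=p_i^{-1}Q^\circ_{s_i^{-1}},\qquad Y_i=q_i^{-1}Q^\circ_{s_i}.
\]
Note that $p_{k\ell}=w^k$ and $q_{k\ell}=s_0w^k$. Hence for fixed $z\in D$ and $|k|$ large,
\begin{equation}\label{eq:far}
J(p_{k\ell})(z)=J(q_{k\ell})(z)=J(w^k)(z).
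\end{equation}

\begin{lemma}\label{lem:read}
Let $w$ be a cyclically reduced word, $i\in\Z$ and $z\in D$.
\begin{enumerate}
\item\label{r:cover} We have $X_i\cup Y_i=S$ and $X_{i+1}\subsetneq X_i$.
\item\label{r:lim} If $z\in X_i$ then $\alpha_w(z)=J(p_i)(z)$. If $z\in Y_i$ then $\omega_w(z)=J(q_i)(z)$.
\item\label{r:mark} If $p_iz$ lies in a marker of $s_i$, then $\mu_w(z)=J(s_i)(p_iz)$.
\item\label{r:centre} If $|\mu_w(z)|=2N$, then for some $j$ the point $p_jz$ is the centre of a marker of $s_j$, and $s_j$ has the sign of $\mu_w(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equality $X_i\cup Y_i=S$ is (b). By (c), the element $p_jp_{j+1}^{-1}=s_j^{-1}a_j^{-1}$ maps each component of $Q_{s_{j+1}^{-1}}$ affinely into $Q^\circ_{s_j^{-1}}$. So $X_j$ contains the closure of $X_{j+1}$, which gives (\ref{r:cover}). It also follows that $p_jp_i^{-1}$ is affine on the components of $Q_{s_i^{-1}}$ for all $j\le i$. Hence $J(p_j)(z)=J(p_i)(z)$ whenever $z\in X_i$ and $j\le i$.

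Similarly $q_{j+1}q_j^{-1}=s_{j+1}a_j$ maps each component of $Q_{s_j}$ affinely into $Q^\circ_{s_{j+1}}$. Hence $J(q_j)(z)=J(q_i)(z)$ whenever $z\in Y_i$ and $j\ge i$. Together with \eqref{eq:far} this proves (\ref{r:lim}).

In (\ref{r:mark}) we have $z\in X_i\cap Y_i$, so $\mu_w(z)=J(q_i)(z)-J(p_i)(z)=J(s_i)(p_iz)$.

We turn to (\ref{r:centre}). If $z$ lay in all the sets $X_j$, or in all the sets $Y_j$, then (\ref{r:lim}) and \eqref{eq:far} would give $\mu_w(z)=0$. So by (\ref{r:cover}) there is a largest $k$ with $z\in X_k$, and then $z\in Y_{k+1}$. By (\ref{r:lim}),
\begin{align*}
\mu_w(z)&=J(q_{k+1})(z)-J(p_k)(z)\\
&=J(s_{k+1})(p_{k+1}z)+J(a_k)(q_kz)+J(s_k)(p_kz).
\end{align*}
Since $2N>3C$, property (d) shows that $p_jz$ lies in a marker of $s_j$ for $j=k$ or $j=k+1$. By (\ref{r:mark}) and (d) it is the centre of that marker, and the signs agree.
\end{proof}

The next lemma is the key step. It shows that a conjugating element is determined by its effect on one marker. Objects attached to a second word $w'$ are denoted with primes.

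\begin{lemma}\label{lem:match}
Let $w,w'$ be cyclically reduced words, and let $g\in G\smallsetminus A_1$ satisfy $gwg^{-1}=w'$. Then for every $i\in\Z$ there is $j\in\Z$ such that
\[
p'_jg=c_{s_i^{-1}}\,p_i,\qquad q'_jg=c_{s_i}\,q_i,\qquad gX_i=X'_j .
\]
\end{lemma}

\begin{proof}
Write $s=s_i$, and let $m$ be the centre of a marker of $s$. By Lemma \ref{lem:read}(\ref{r:mark}) we have $\mu_w(p_i^{-1}m)=\pm2N$, with the sign of $s$. By \eqref{eq:conj} and Lemma \ref{lem:read}(\ref{r:centre}) there is $j$ such that $m'=p'_jgp_i^{-1}m$ is the centre of a marker of the letter $s'=s'_j$, and $s'$ has the sign of $s$.

The letters of a given sign have two markers between them. So either $(s',m')=(s,m)$, in which case we put $b=c=1$, or $(s',m')=(s^*,c_{s^{-1}}m)$, in which case we put $b=c_{s^{-1}}$ and $c=c_s$. In both cases, \eqref{eq:star} gives
\[
s'b=cs,\qquad bQ_{s^{-1}}=Q_{s'^{-1}},\qquad cQ_s=Q_{s'} .
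\]
By (a), the elements $b$ and $c$ are affine on the components of $Q_{s^{-1}}$ and $Q_s$ respectively. Define
\[
g_0=p_j'^{-1}\,b\,p_i=q_j'^{-1}\,c\,q_i .
\]
Then $g_0X_i=X'_j$ and $g_0Y_i=Y'_j$. We show that $g=g_0$ by applying Lemma \ref{lem:basic}(\ref{b:rig}) to $g_0^{-1}g$.

\emph{Step 1: $g$ and $g_0$ agree on an arc.} Put $e=p'_jgp_i^{-1}$, so that $em=m'$. Let $H=[m,m_+]$ and $H'=[m',m'_+]$ be the right halves of the two markers. By Lemma \ref{lem:read}(\ref{r:mark}) and (d), the point $m_+$ is the first point of $D$ after $m$ at which $|\mu_w\circ p_i^{-1}|\ge N$. Likewise $m'_+$ is the first point of $D$ after $m'$ at which $|\mu_{w'}\circ p_j'^{-1}|\ge N$. By \eqref{eq:conj} we have $\mu_w\circ p_i^{-1}=\mu_{w'}\circ p_j'^{-1}\circ e$. Hence $eH=H'$.

Let $z\in D$ with $p_iz\in H$. Then $z\in X_i$ and $gz\in X'_j$. By \eqref{eq:conj} and Lemma \ref{lem:read}(\ref{r:lim}),
\[
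J(p_i)(z)=J(p'_j)(gz)+J(g)(z)=J(ep_i)(z)=J(e)(p_iz)+J(p_i)(z).
\]
So $e$ has no breakpoint in $H$. Thus $e$ and $b$ both map $H$ affinely onto $H'$, and therefore $g=g_0$ on $p_i^{-1}H$.

\emph{Step 2: if $z\in D$ and $gz=g_0z$, then $J(g)(z)=J(g_0)(z)$.} Suppose first that $z\in X_i$. Then $gz=g_0z\in X'_j$, so \eqref{eq:conj} and Lemma \ref{lem:read}(\ref{r:lim}) give
\[
J(g)(z)=J(p_i)(z)-J(p'_j)(g_0z).
\]
The right side equals $J(g_0)(z)$, because $p'_jg_0=bp_i$ and $b$ is affine near $p_iz$. If $z\notin X_i$, then $z\in Y_i$ and $gz=g_0z\in Y'_j$. Using $\omega$ in place of $\alpha$ we get
\[
J(g)(z)=J(q_i)(z)-J(q'_j)(g_0z).
\]
This again equals $J(g_0)(z)$, because $q'_jg_0=cq_i$ and $c$ is affine near $q_iz$.

So $g_0^{-1}g$ is the identity on an arc and has jump $0$ at each of its fixed points in $D$. Hence $g=g_0$. Since $g\notin A_1$, the case $b=c=1$ does not occur, and the lemma follows.
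\end{proof}

\begin{prop}\label{prop:mal}
The subgroup $A_1$ is malnormal in $G$.
\end{prop}

\begin{proof}
Suppose that $gwg^{-1}=w'$ with $w,w'\in A_1\smallsetminus\{1\}$ and $g\in G\smallsetminus A_1$. After multiplying $g$ on both sides by elements of $A_1$, we may assume that each of $w,w'$ lies in $A$ or is a cyclically reduced word. They do not both lie in $A$, since $A$ is malnormal. For a nontrivial element of $A$ we have $|\mu|\le C$ by (d), whereas for a cyclically reduced word $|\mu|$ takes the value $2N$. By \eqref{eq:conj}, both $w$ and $w'$ are therefore cyclically reduced words.

Lemma \ref{lem:match}, applied to $g$ and to $g^{-1}$, shows that $g$ maps the family $\{X_i\}_{i\in\Z}$ onto the family $\{X'_j\}_{j\in\Z}$. Both families are strictly decreasing. So the index $j$ in that lemma is determined by $i$, and $i\mapsto j$ is an increasing bijection of $\Z$. If $i$ corresponds to $j$, then $i+1$ corresponds to $j+1$, and
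\[
c_{s_{i+1}^{-1}}\,a_iq_i=c_{s_{i+1}^{-1}}\,p_{i+1}=p'_{j+1}g=a'_jq'_jg=a'_j\,c_{s_i}\,q_i .
\]
Cancelling $q_i$ gives
\begin{equation}\label{eq:dc}
c_{s_{i+1}^{-1}}\,a_i=a'_j\,c_{s_i}.
\end{equation}
In both cases (I) and (II), a negative letter $s$ is determined among all letters by the double coset $Ac_sA$. Choose $i$ so that one of $s_i$ and $s_{i+1}^{-1}$ is negative: take $i=0$ if $s_0$ is negative, and $i=-1$ otherwise. Then \eqref{eq:dc} forces $s_i=s_{i+1}^{-1}$, and shows that $c_{s_i}=v^{\pm1}$ conjugates $a_i$ into $A$. Since $v\notin A$ and $A$ is malnormal, $a_i=1$. This contradicts the assumption that $w$ is cyclically reduced.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:tec}]
By Lemma \ref{lem:cases} we may assume that (I) or (II) holds. Let $A_1$ be the group constructed in Section \ref{sec:gens}. By Propositions \ref{prop:pp} and \ref{prop:mal} it is admissible and has $A$ as a free factor. Finally $v=h^{-1}tf\in A_1tA_1$.
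\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:tec}, the union $B$ of a complete chain is free and gives a sharply $2$-transitive action of characteristic $2$. If $A$ is admissible, then jumps are bounded on $A\cup AtA$ by Lemma \ref{lem:adm}(\ref{a:bd}). They are not bounded on $G$, as the elements $\beta^N$ show. Hence
\begin{equation}\label{eq:notall}
G\neq A\cup AtA .
\end{equation}
So a complete chain never stabilizes, and $B$ has infinite rank. A nontrivial abelian normal subgroup of $G$ would act regularly on $G/B$, and the quotient of $G$ by it would be isomorphic to $B$. As $G$ is finitely generated, there is no such subgroup, and the action is non-split.

It remains to produce many actions. We claim that every admissible $A$ is a free factor of two admissible subgroups $A',A''$ that are not contained in a common torsion-free subgroup of $G$. By \eqref{eq:notall} and Theorem \ref{thm:tec}, $A$ is a proper free factor of an admissible subgroup $A'$. Take $g\in A'\smallsetminus A$, and apply Theorem \ref{thm:tec} to $A$ and $g$ to get $A''$ with $g\in A''tA''$. Then $t\in\langle A',A''\rangle$, which proves the claim.

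Start from the trivial subgroup, and insert this choice between $A'$ and $A''$ before each step of the construction in Corollary \ref{cor:tec}. We obtain a complete chain for each infinite binary sequence, and different sequences give different unions. Equivalent actions have conjugate point stabilizers, and a subgroup of $G$ has at most countably many conjugates. So we have found $2^{\aleph_0}$ pairwise inequivalent actions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
For each odd prime $p$ the group $T_{p+1,1}$ is infinite, simple and of type $F_\infty$, and it is sharply $2$-transitive by Theorem \ref{thm:main}. These groups are distinguished by their torsion. Let $q$ be a prime. An element of order $q$ has a power with a lift whose $q$-th power is $x\mapsto x+1$. As in the proof of Theorem \ref{thm:odd}, this gives a solution of $q\kappa=1$ in $\Z/p\Z$, so $q\ne p$. Conversely, if $q\ne p$, choose $k\geq1$ with $qk\equiv1\pmod p$. Cut the circle into $qk$ standard arcs and move each of them $k$ places forward. This is an element of order $q$.
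\end{proof}

\end{document}
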